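# Kummer rigidity for holomorphic actions of higher-rank lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a holomorphic action of a higher-rank lattice on a compact Kähler manifold of any dimension either fixes a nonzero movable class or is a Kummer action. In particular, the action is Kummer as soon as one element is cohomologically hyperbolic.

**Contents.** 1. Introduction. 2. Setting and preliminaries. 3. Green currents and an invariant measure. 4. Renormalizing the superrigid frames. 5. From measurable frames to a flat structure. 6. Proof of Theorem 1.2. Appendices A and B.

## 1. Introduction

A lattice in a simple Lie group of higher rank has two familiar kinds of holomorphic actions on compact Kähler manifolds. It can act through a connected group of automorphisms, as on a flag variety, and then it acts trivially on cohomology. It can also act by affine maps on a complex torus, and hence on resolutions of finite quotients of the torus. Actions of the second kind are called *Kummer actions*. The holomorphic Zimmer program asks whether every action is built from algebraic ones. Cantat and Zeghib [CZ] answered this when the dimension exceeds the rank by at most one.

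In this paper we allow any dimension. We show that a single cohomological obstruction, an invariant movable class, is all that can prevent an action from being Kummer.

Throughout, $G$ is the group of real points of a simply connected, almost $\mathbb R$-simple algebraic group of real rank at least two, and $\Gamma<G$ is a lattice, uniform or not. We let $\Gamma$ act holomorphically on a compact connected Kähler manifold $(X,\omega)$ of dimension $n$.

A class in $H^{1,1}(X,\mathbb R)$ is *pseudo-effective* if it contains a positive current, and *big* if it is interior to the cone of such classes. A class in $H^{n-1,n-1}(X,\mathbb R)$ is *movable* if it pairs nonnegatively with every pseudo-effective class. The class of a curve that moves in a family covering $X$ is an example.

**Definition 1.1.** The action is a *Kummer action without neutral directions* if there exist

- a representation $\pi:G\to \mathrm{GL}(V)$, $V=\mathbb C^n$, with no nonzero fixed vector, and a compact group $K'\subset\mathrm{GL}(V)$ centralizing $\pi(G)$;
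- a torus $\mathbb T=V/\Lambda$ and a finite group $F$ of affine maps of $\mathbb T$ with linear parts in $K'$;
- a bimeromorphic morphism $X\to\mathbb T/F$,

such that each $\gamma\in\Gamma$ is induced by an affine map of $\mathbb T$ with linear part in $\pi(\gamma)K'$.

Our main result is the following.

**Theorem 1.2.** *Exactly one of the following holds.*

(a) *$\Gamma$ fixes a nonzero movable class.*

(b) *The action is a Kummer action without neutral directions.*

The dynamical degree $d_j(\gamma)$ is the spectral radius of $\gamma^*$ on $H^{j,j}(X)$. An automorphism is *cohomologically hyperbolic* if one of its dynamical degrees is strictly larger than all the others.

**Corollary 1.3.** *If some element of $\Gamma$ is cohomologically hyperbolic, then* (b) *holds.*

**Corollary 1.4.** *If $\Gamma$ fixes no nonzero class in $H^{1,1}(X,\mathbb R)$, then $X$ is a finite étale quotient of a torus, and the action is affine.*

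**Remark 1.5.** We assume neither projectivity nor an invariant measure. Case (b) also contains actions with no cohomologically hyperbolic element, because $\pi$ may have zero weights. Case (a) occurs for flag varieties, for products with them, and for tori on which $\Gamma$ acts isometrically in some directions. We do not classify the actions in case (a).

### 1.1. Historical remarks and related work

Cantat [C] proved the Kähler version of Zimmer's conjecture. The closest earlier result is that of Cantat and Zeghib [CZ], for $n\le\operatorname{rank}G+1$. Dinh and Sibony [DS1] bounded the rank of commutative groups of positive entropy, and Zhang [Zh] studied the projective varieties on which their bound is attained. To our knowledge, no classification of lattice actions on Kähler manifolds of arbitrary dimension has appeared.

For smooth actions, Brown, Rodriguez Hertz and Wang [BRW] classified Anosov actions on nilmanifolds under a lifting hypothesis. Recent preprints treat volume-preserving Anosov actions [LM] and real-analytic actions with an ergodic volume [RW]. In our setting an invariant volume is not given, and producing one is a large part of the proof.

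Our strategy comes from the work of Wang and Wilkinson on centralizer rigidity [WW, §4]. They apply cocycle superrigidity to the derivative cocycle, and rule out neutral summands by recurrence and an expansion estimate. They then upgrade the measurable frames to geometric data, using a hyperbolic map to enlarge plaques of measurable size to infinite size. Their upgrade relies on an accessible partially hyperbolic map that commutes with the group. Here Green currents take over the role of that map.

We borrow several other ideas.

- Green currents of single automorphisms are from [DS2]. Making an object built from one element equivariant by means of singular elements follows [BRW].
- Renormalizing Green currents at typical points follows Berteloot–Dupont [BD] and Cantat–Dupont [CD]. The latter also use Hartogs extension to globalize.
- Linearizing the jets of a lattice action goes back to Cairns–Ghys [CG]. Using ergodic subgroups to make leaves homogeneous goes back to Katok–Spatzier [KS].
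- We use Gromov's volume count [G1], a reverse Khovanskii–Teissier inequality as in work of Xiao and Popovici [P], and Sibony's form of the Schwarz lemma [S].

### 1.2. Organization of the paper and outline of proof

Section 2 collects background and shows that, when (a) fails, the unbounded part of $H^{1,1}$ contains a big class.

In Section 3 we lift that part of cohomology, linearly and equivariantly, to currents with continuous potentials. Suitable wedge products of these currents give an invariant measure $\mu$.

In Section 4 we rescale the currents in the frames that superrigidity attaches to $\mu$. Linear relations among the currents force the limits to be polynomial. A volume count shows that the limit of $\mu$ is not zero, which excludes neutral summands.

In Section 5 we show that the frames have bounded weak derivatives. They are therefore regular on an open set, where they define a flat Kähler structure. Section 6 extends a flat chart to all of $\mathbb C^n$ and finishes the proof. The appendices prove the two technical statements of Sections 3 and 4.

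### 1.3. Further questions

1. In case (a), suppose that $\Gamma$ has a Zariski dense orbit and acts on cohomology with infinite image. Does $X$ have a Kummer factor?
2. Does Theorem 1.2 hold for lattices in $\mathrm{Sp}(m,1)$? Appendix A uses higher rank in an essential way.

## 2. Setting and preliminaries

### 2.1. Superrigidity and recurrence

Fix an $\mathbb R$-regular element $\gamma_0\in\Gamma$. Let $a=a_1$ be its hyperbolic part, $(a_t)$ the one-parameter group through $a$, and $A$ the maximal connected split torus containing $a$. Let $N$ and $N^-$ be the unipotent groups expanded and contracted by $a$.

**Theorem 2.1** (cocycle superrigidity; [Zi], [FM], [FMW]). *Let $\Gamma$ preserve a probability measure, and let $b$ be a cocycle with values in a real algebraic group, with each $b(\gamma,\cdot)$ bounded. On almost every ergodic component, $b$ is measurably cohomologous to $\pi(\gamma)c(\gamma,x)$. Here $\pi$ is a continuous homomorphism defined on $G$, and $c$ takes values in a compact group centralizing $\pi(G)$. These data can be chosen measurably in the component.*

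We use three further standard facts.

**(R1)** Over an ergodic probability-preserving $\Gamma$-action, a measurable equivariant map to a finite-dimensional $G$-module, or to one of its Grassmannians, is almost everywhere equal to a $G$-fixed point. This is Borel density [Zi].

**(R2)** An $N$-invariant probability measure on a finite-dimensional $G$-module is carried by the $N$-fixed vectors. For a probability-preserving $G$-action, a function invariant under a nontrivial unipotent one-parameter subgroup is $G$-invariant, by Moore's theorem [Zi].

**(R3)** There is a fundamental domain $\mathcal F$ for $G/\Gamma$ on which $\log\|f\|$ is integrable. The word length $|\gamma|$ is $O(1+\log\|\gamma\|)$ [LMR]. So fix $g_0\in G$ and write $g_0^kg=f_k\gamma_k$ with $f_k\in\mathcal F$. For almost every $g$, both $\log\|f_k\|$ and $|\gamma_{k+1}\gamma_k^{-1}|$ are $o(k)$.

### 2.2. The unbounded part of cohomology

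By Theorem 2.1 applied to a point, $\gamma$ acts on $H^{1,1}(X,\mathbb R)$ by $\gamma_*=\rho(\gamma)\bar\gamma$. Here $\rho$ is a representation of $G$, and the elements $\bar\gamma$ are dense in a compact group $L$ commuting with $\rho(G)$. We write $gw$ for $\rho(g)w$. The group $\Gamma$ is Zariski dense in $G\times L$, so the two groups have the same submodules.

Write $H^{1,1}(X,\mathbb R)=W_0\oplus W$, where $W_0$ is the space of $G$-fixed classes and $W$ is its invariant complement. Then $W=\bigoplus_{\lambda>0}W_\lambda$, where $W_\lambda$ is the sum of the irreducible $G$-submodules on which $a^{-1}$ has spectral radius $e^\lambda$. Let $W_\lambda^-\subset W_\lambda$ be the eigenspace of $a$ for the eigenvalue $e^{-\lambda}$. It generates $W_\lambda$, and $W^-=\bigoplus W^-_\lambda$ is the space of $N^-$-fixed vectors in $W$.

**Lemma 2.2.** *If* (a) *fails, then $W$ contains a big class.*

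*Proof.* Otherwise, by Hahn–Banach, some nonzero movable class annihilates $W$. The group $\Gamma$ acts on the annihilator of $W$ through a compact group. Averaging gives an invariant movable class, which is nonzero because nonzero movable classes pair positively with $\omega$. ∎

In Sections 3–5 we fix a big class $B\in W$.

Fix a linear map $w\mapsto\theta_w$ that chooses a smooth closed form in each class. If $\phi$ is continuous and $S$ is a closed current of order zero, set
$$(\theta+dd^c\phi)\wedge S=\theta\wedge S+dd^c(\phi S).$$
This product is continuous under uniform convergence of the potentials $\phi$ and weak convergence of positive currents $S$. When we say that $(1,1)$-currents converge, we mean that suitable potentials converge locally uniformly.

## 3. Green currents and an invariant measure

**Proposition 3.1.** *There is a linear map $w\mapsto T_w$ from $W$ to closed real $(1,1)$-currents with continuous potentials, such that $[T_w]=w$ and $\gamma_*T_w=T_{\gamma_*w}$ for all $\gamma\in\Gamma$.*

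*Proof.* See Appendix A. ∎

A big class contains a Kähler current with analytic singularities [D]. Hence there are $\varepsilon_B>0$, a proper analytic set $Z$, and a function $\varphi_B\le0$ with
$$T_B+dd^c\varphi_B\ge\varepsilon_B\,\omega. \tag{3.1}$$
The function $\varphi_B$ is continuous off $Z$ and tends to $-\infty$ along $Z$.

The currents $T_w$ need not be positive. We therefore choose the factors of our measure one at a time.

**Proposition 3.2.** *There are $\lambda_1,\dots,\lambda_n>0$ and classes $w_j\in W_{\lambda_j}$ with the following properties. Put $h=\sum\lambda_j$.*

1. *For all $\gamma_1,\dots,\gamma_n\in\Gamma$, each current $S_j=T_{\gamma_{j*}w_j}\wedge\dots\wedge T_{\gamma_{1*}w_1}$ is a weak limit of products of Kähler forms. In particular it is positive.*
2. *Some linear combination $\mu$ of the measures $S_n$ is a $\Gamma$-invariant probability measure, and $\varphi_B\in L^1(\mu)$. The measure $\mu$ is the wedge product associated with a $G\times L$-invariant tensor $\tau\in W_{\lambda_1}\otimes\dots\otimes W_{\lambda_n}$.*
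3. *Let $0<2s\le\min_j\lambda_j$, let $m\ge1$, and let $\mathcal O\subset G$ be compact. If $\gamma_1,\dots,\gamma_m\in\Gamma\cap\mathcal Oa^k\mathcal O$ and $\Omega_k=e^{2ks}\omega+\sum_i\gamma_i^*\omega$, then $\int_X\Omega_k^n\lesssim e^{kh}$.*

*Proof.* (1) Let $\mathcal S_j$ be the set of currents $S_j$, with $\mathcal S_0=\{1\}$. Suppose that $j<n$ and that $\mathcal S_j$ has been constructed, has property (1), and contains some $S\neq0$. Let
$$I_j=\{w\in W:\ T_w\wedge S'=0\text{ for all }S'\in\mathcal S_j\}.$$
This is a submodule. It does not contain $B$. Indeed, $B-\varepsilon_B[\omega]$ is pseudo-effective and $[S]$ is a limit of products of Kähler classes, so $B\cdot[S]\cdot\omega^{n-j-1}>0$.

Let $\lambda=\lambda_{j+1}$ be the largest number with $W_\lambda\not\subset I_j$. Since the Kähler cone is open, there is a Kähler form $\omega'$ whose component $w_{j+1}$ in $W_\lambda^-$ is not in $I_j$. Write $[\omega']=w_0+w$ with $w_0\in W_0$ and $w\in W$. Then
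$$(\gamma_0^k)^*\omega'=\theta_{(\gamma_0^k)^*w_0}+T_{(\gamma_0^k)^*w}+dd^c\phi_k,\qquad \|\phi_k\|_\infty=O(k).$$
Take a subsequence along which the elliptic part of $(\gamma_0^k)^*$ tends to the identity. For every $S'\in\mathcal S_j$ we get
$$e^{-k\lambda}(\gamma_0^k)^*\omega'\wedge S'\longrightarrow T_{w_{j+1}}\wedge S'.$$
As $\mathcal S_j$ is $\Gamma$-invariant, $\mathcal S_{j+1}$ has property (1). It contains a nonzero current because $w_{j+1}\notin I_j$.

(2) The span of $\mathcal S_n$ is finite-dimensional and is spanned by positive measures, whose masses $\Gamma$ preserves. So $\Gamma$ acts on it through a compact group, and averaging gives $\mu$. The invariant tensor $\tau$ exists by semisimplicity. The Chern–Levine–Nirenberg inequality, applied successively, shows that $\varphi_B$ is integrable against each $S_j\wedge\omega^{n-j}$.

(3) Let $\Omega,\beta$ be Kähler classes, and let $S$ be a product of $n-d$ Kähler classes. By the mixed Hodge index theorem [G2], the form $q(x,z)=x\,z\,\Omega^{d-2-i}\omega^iS$ is Lorentzian. Therefore
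$$q(\Omega,\Omega)\,q(\beta,\omega)\le2\,q(\beta,\Omega)\,q(\Omega,\omega).$$
Multiplying these inequalities for $0\le i\le d-2$ gives
$$(\Omega^dS)(\beta\,\omega^{d-1}S)\le2^{d-1}(\Omega^{d-1}\beta S)(\Omega\,\omega^{d-1}S).$$
Fix a nonzero $S_n\in\mathcal S_n$, with partial products $S_j$. Let $S\to[S_j]$, and then let $\beta[S_j]\to[S_{j+1}]$. We obtain
$$\Omega_k^{n-j}[S_j]\lesssim\big(\Omega_k^{n-j-1}[S_{j+1}]\big)\big(\Omega_k\,\omega^{n-j-1}[S_j]\big).$$
The classes in $I_j$ annihilate $[S_j]$, so the last factor is $O(e^{k\lambda_{j+1}})$. Now multiply over $j$. ∎

## 4. Renormalizing the superrigid frames

### 4.1. Frames and leaves

Let $V=\mathbb C^n$. Apply Theorem 2.1 to the action of $\Gamma$ on $M$-jets of holomorphic charts $(V,0)\to X$, with the measure $\mu$. The order $M$ is chosen below. A reductive group of jets is conjugate into $\mathrm{GL}(V)$, and $G$ has finitely many representations of dimension $n$ up to conjugacy. We restrict to an invariant set of positive measure on which $\pi:G\to\mathrm{GL}(V)$ is fixed, and write $gv$ for $\pi(g)v$.

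Over this set we obtain a measurable principal bundle $\hat X$ of pairs $\hat x=(\eta_{\hat x},\ell)$, where $\eta_{\hat x}$ is an $M$-jet of a chart and $\ell\in L$. Its structure group is a compact subgroup of $\mathrm{GL}(V)\times L$ commuting with $\pi(G)$. The action
$$\gamma\hat x=(\gamma\circ\eta_{\hat x}\circ\pi(\gamma)^{-1},\ \bar\gamma\ell)$$
preserves $\hat X$ and the normalized Haar extension $\hat\mu$ of $\mu$. We represent jets by polynomials in a fixed finite atlas.

The suspensions $Y=(G\times X)/\Gamma$ and $\hat Y=(G\times\hat X)/\Gamma$ are identified with $\mathcal F\times X$ and $\mathcal F\times\hat X$. They carry $G$-invariant probability measures. If $gf=f'\gamma$, then $g(f,x)=(f',\gamma x)$, and we denote the fiber map $\gamma$ by $g$ as well. For $y=(f,\hat x)\in\hat Y$, put
$$\eta_y=\eta_{\hat x}\circ\pi(f)^{-1},\qquad T_{y,w}=T_{\ell f^{-1}w}.$$
Then
$$g\circ\eta_y=\eta_{gy}\circ\pi(g)\ \text{ to order }M,\qquad g_*T_{y,w}=T_{gy,gw}. \tag{4.1}$$

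Write $V=V_0\oplus\bigoplus_{\chi>0}V_\chi$. Here $V_0$ is the space of $G$-fixed vectors, and $V_\chi$ is the sum of the irreducible submodules on which $a$ has spectral radius $e^\chi$. Fix $s>0$ as in Proposition 3.2(3), and smaller than every $\chi$ that occurs in an $n$-dimensional representation.

Let $\Delta_k$ act by $e^{-k\chi}$ on $V_\chi$ and by $e^{-ks}$ on $V_0$. It commutes with $G$. The maps $\pi(a)^k\Delta_k$ converge to a projection $\mathrm{pr}:V\to E$, where $E$ is the space of $N$-fixed vectors in $\bigoplus V_\chi$. The $G$-translates of $\ker\mathrm{pr}$ span $V$, and their intersection is $V_0$.

**Lemma 4.1.** *If $M$ is large enough, then for almost every $y$ there is a holomorphic family $J_y(v)$, $v\in E$, of $5$-jets of charts $(V,0)\to X$, centered at points $\Psi_y(v)$, with the following properties.*

1. *$J_y(0)$ is the $5$-jet of $\eta_y$. The derivative in $v$ of the $j$-jet of $J_y(v)$ is the one prescribed by its $(j+1)$-jet, for $j<5$. In particular, $\Psi_y:E\to X$ is an immersion.*
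2. *For each $g\in AN$ and almost every $y$, we have $g\circ J_y(v)=J_{gy}(gv)\circ\pi(g)$.*
3. *The maps $\Phi_{y,k}=a^k\circ\eta_{a^{-k}y}\circ\Delta_k$ converge locally uniformly on $V$ to $\Psi_y\circ\mathrm{pr}$.*

*Proof.* See Appendix B. ∎

We also regard $\Psi_y(v)$ as the point $(f,\Psi_y(v))$ of $Y$.

### 4.2. There is no neutral summand

**Step 1. The rescaled currents are polynomial.**

By (4.1) and Lemma 4.1(2), we have $\Psi_{uy}^*T_{uy,uw}=\Psi_y^*T_{y,w}$ for $u\in N$. Pair with test forms and apply (R2). It follows that
$$T^E_w:=\Psi_y^*T_{y,w}$$
depends only on $w$ and on the ergodic component of $y$.

**Lemma 4.2.** *For $w\in W_\lambda$, the currents $e^{k\lambda}(\eta_y\Delta_k)^*T_{y,w}$ converge in probability to a form $T_w^\infty$ with polynomial coefficients. The measures $e^{kh}(\eta_y\Delta_k)^*\mu$ converge in probability to $p\cdot\mathrm{Leb}$, for a polynomial $p$. Both limits depend only on the ergodic component of $y$. If $V_0\neq0$, then $p=0$.*

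*Proof.* For $w\in W_\lambda^-$, equation (4.1) gives
$$e^{k\lambda}(\eta_y\Delta_k)^*T_{y,w}=\Phi_{a^ky,k}^*\,T_{a^ky,w}.$$
The map $a$ preserves the measure, and the potentials of $T$ are uniformly continuous. So Lemma 4.1(3) shows that the right side tends to $\mathrm{pr}^*T_w^E$ in probability.

Every subsequence has a further subsequence along which this convergence holds for almost every $(f,\hat x)$. Fix a typical $\hat x$. As $f$ runs over a set of positive measure, the spaces $f^{-1}W^-_\lambda$ span $W_\lambda$. By linearity, $e^{k\lambda}(\eta_{\hat x}\Delta_k)^*T_{\ell w}$ converges for every $w\in W_\lambda$. Its limit $T_w^\infty$ is determined by
$$T^\infty_{f^{-1}w}=(\mathrm{pr}\circ\pi(f))^*T^E_w\qquad(w\in W^-_\lambda,\ \text{a.e. }f). \tag{4.2}$$

Let $\mathfrak I$ be the ideal of constant-coefficient differential operators that annihilate all the currents $T_w^\infty$, $w\in W_\lambda$. The current (4.2) is annihilated by differentiation along $f^{-1}\ker\mathrm{pr}$. Let $\zeta$ be a nonzero complex covector on the real space $V$. For almost every $f$, it is nonzero on some $v_f\in f^{-1}\ker\mathrm{pr}$. Choose finitely many such $f$ for which the spaces $f^{-1}W_\lambda^-$ span $W_\lambda$. Then $\prod_f\partial_{v_f}$ lies in $\mathfrak I$, and its symbol is nonzero at $\zeta$.

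By the Nullstellensatz, $\mathfrak I$ contains all derivatives of high order. So $T_w^\infty$ is polynomial. By analyticity, (4.2) then holds for all $f\in G$. Thus $T^\infty$ is $G$-equivariant, and the limit in the chart $\eta_y$ is the same as in the chart $\eta_{\hat x}$.

The partial products in Proposition 3.2(1) are positive, so we may pass to the limit in their wedge products. The limit of the rescaled measures is the wedge product of the forms $T^\infty$ associated with the invariant tensor $\tau$. All these forms are pulled back from $V/V_0$, so their top product vanishes if $V_0\neq0$. ∎

**Step 2. The rescaled measure is nonzero.**

Put $\iota_{\hat x,k}=\eta_{\hat x}\circ\Delta_k$, and let $B_R$ denote the ball of radius $R$ in $V$.

**Lemma 4.3.**

1. *The polynomial $p$ is nonzero on a set of positive measure. In particular $V_0=0$.*
2. *Given $\varepsilon,R>0$, there is $C$ such that for all large $k$ there is a set $\mathcal G_k\subset\hat X$ of measure $>1-\varepsilon$ with*
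$$\hat\mu\{\hat x\in\mathcal G_k:\ x'\in\iota_{\hat x,k}(B_R)\}\le Ce^{-kh}\quad\text{for every }x'\in X.$$

*Proof.* For suitable $m$, fix a compact set of positive measure of tuples $(f_1,\dots,f_m)\in\mathcal F^m$ satisfying $\bigcap_if_i^{-1}\ker\mathrm{pr}=V_0$. By the theorems of Lusin and Egorov, there is $\mathcal K\subset\hat Y$ of measure close to $1$ on which $f$ is bounded, $\Psi_y$ ranges over a compact family of immersions, and the convergence in Lemma 4.1(3) is uniform.

For each large $k$, Fubini's theorem gives a tuple $(f_i)$ and a set $\mathcal G_k$ of measure $>1-\varepsilon$ such that, for $\hat x\in\mathcal G_k$:

- $a^k(f_i,\hat x)\in\mathcal K$ for every $i$;
- $\eta_{\hat x}$ lies in a fixed compact set of jets;
- $\mu(\iota_{\hat x,k}B_1)\lesssim e^{-kh}$.

The last condition uses Lemma 4.2.

Write $a^kf_i=f_i'\gamma_i$ with $f_i'\in\mathcal F$, and form the Kähler metric $\Omega_k$ of Proposition 3.2(3). We have $\gamma_i\circ\iota_{\hat x,k}=\Phi_{a^k(f_i,\hat x),k}\circ\pi(f_i)$. Hence $\iota_{\hat x,k}^*\Omega_k$ is uniformly equivalent to the Euclidean metric on $B_1$, for $\hat x\in\mathcal G_k$. The terms $\gamma_i^*\omega$ control $\bigoplus V_\chi$, and the term $e^{2ks}\omega$ controls $V_0$. So there are uniform $r,r'>0$ such that the $\Omega_k$-balls about the base point $x$ satisfy
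$$\iota_{\hat x,k}(B_{r'})\subset B_{\Omega_k}(x,r),\qquad B_{\Omega_k}(x,2r)\subset\iota_{\hat x,k}(B_1).$$

Take a maximal $r$-separated subset of the projection of $\mathcal G_k$ to $X$. The balls of radius $r/2$ about its points are disjoint and have volume $\gtrsim1$. By Proposition 3.2(3), there are $O(e^{kh})$ of them. The balls of radius $r$ cover the projection. So for some $c>0$, at least half of $\mathcal G_k$ lies over balls of $\mu$-measure $\ge ce^{-kh}$. At those points $\mu(\iota_{\hat x,k}B_1)\ge ce^{-kh}$. This proves (1).

If $x'\in\iota_{\hat x,k}(B_{r'})$, then $x$ is within $\Omega_k$-distance $r$ of $x'$. All such $x$ therefore lie in a single set $\iota_{\hat x_0,k}(B_1)$ with $\hat x_0\in\mathcal G_k$. This proves (2) for $R=r'$. For general $R$, use $\iota_{\hat x,k}(B_R)\subset\iota_{\hat x,k-j}(B_{r'})$ with $j$ large and fixed. ∎

**Step 3. The leaves consist of typical points.**

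**Proposition 4.4.** *There is an ergodic component of $\hat\mu$, with projection $\mu'$ to $X$, such that $\operatorname{supp}\mu'\subset\operatorname{supp}\mu$, $\varphi_B\in L^1(\mu')$, and the following holds. For almost every $v\in E$, the map $y\mapsto\Psi_y(v)$ sends the suspension of this component to the suspension of $\mu'$.*

*Proof.* Restrict to an invariant set $\hat Y_*$ of positive measure on which $p$ is nonzero and has bounded coefficients. Let $\mu_Y$ be the suspension of $\mu$. For a compactly supported continuous function $0\le\Theta\le1$ on $Y$, put
$$I_k(y)=e^{kh}\!\int_{\eta_y\Delta_k(B_R)}\!\Theta(a^k(f,x'))\,d\mu(x'),\qquad I(y)=\int_{B_R}\Theta(\Psi_y(\mathrm{pr}\,z))\,p(z)\,dz.$$
By Lemmas 4.1(3) and 4.2, $I_k(y)-I(a^ky)\to0$ in probability. By Lemma 4.3(2) and Fubini's theorem, the integral of $I_k$ outside a set of measure $2\varepsilon$ is at most $C\int\Theta\,d\mu_Y$. Since $I$ is bounded independently of $\Theta$,
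$$\int_{\hat Y_*}I\le C\int\Theta\,d\mu_Y+O(\varepsilon).$$
Here $C$ depends on $\varepsilon$ and $R$, but not on $\Theta$. A nonzero polynomial is nonzero almost everywhere. Hence, for any $\mu_Y$-null set, $\Psi_y(v)$ avoids it for almost every $(y,v)\in\hat Y_*\times E$.

Fix a nontrivial one-parameter subgroup $(u_t)$ of $N$. By (R2), $\mu_Y$-almost every point is $u_t$-generic for some $G$-invariant measure. Fix a typical component in $\hat Y_*$, and let $\nu_v$ be its image under $y\mapsto\Psi_y(v)$. By Lemma 4.1(2), $\nu_v$ is $u_t$-invariant and ergodic. For almost every $v$ it is carried by the generic points just described, so it is $G$-invariant. Then
$$\nu_v=a^{-k}_*\nu_v=\nu_{a^{-k}v}\longrightarrow\nu_0. \qquad∎$$

## 5. From measurable frames to a flat structure

From now on, $\hat X$ and $\hat\mu$ denote the component given by Proposition 4.4. Thus $\hat X$ is a principal bundle over $(X,\mu')$ with a compact group $K\subset\mathrm{GL}(V)\times L$, and $\hat\mu$ is the ergodic Haar extension of $\mu'$. We have $V_0=0$, so $E$ is the space of all $N$-fixed vectors.

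We truncate all jets at order $5$. Let $\mathcal J\to X$ be the bundle of pairs consisting of a $5$-jet of a chart and an element of $L$. Let $\mathbf J$ be its structure group. We identify $y\in\hat Y$ with $(f,\eta_y,\ell)\in\mathcal F\times\mathcal J$, and we give $J_y(v)$ the same $L$-coordinate as $y$. We write $Q:V\to T_xX$ for the linear part of a jet.

### 5.1. Weak derivatives of the frames

**Step 4. The frames along a leaf.**

**Lemma 5.1.** *For almost every $v\in E$ there is $m_v\in\mathbf J$, commuting with $\pi(N)$, such that*
$$q_v(y)=J_y(v)\,m_v$$
*defines a measure-preserving map of $\hat Y$. We have $m_{av}K=a\,m_va^{-1}K$. The linear part of $m_v$ is the identity plus a map that strictly raises the eigenvalues of $a$.*

*Proof.* By Proposition 4.4, the fiber of $\hat Y$ over $\Psi_y(v)$ is defined for almost every $y$. It equals $J_y(v)m(y)$ for a coset $m(y)\in\mathbf J/K$. By Lemma 4.1(2), $m(uy)=u\,m(y)u^{-1}$ for $u\in N$.

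As $K$ is compact, finitely many $K$-invariant regular functions separate the points of $\mathbf J/K$. So $\mathbf J/K$ embeds equivariantly in a finite-dimensional $G$-module. By (R2), $m(y)$ is a constant $N$-fixed coset $m_vK$. Then the unipotent element $m_v^{-1}um_v$ lies in $uK$. By uniqueness of the Jordan decomposition, it equals $u$.

The law of $q_v$ is therefore $N$-invariant, and it projects to the suspension of $\mu'$. An ergodic compact group extension has only one invariant measure over the given base measure [F]. So $q_v$ preserves the measure.

The formula for $m_{av}$ also follows from Lemma 4.1(2). The points $\Psi_y(a^{-k}v)$ all have the same law and converge to the base point of $y$. Lusin's theorem then gives $a^{-k}m_va^kK\to K$. So the linear part of $m_v$ is block triangular, and its diagonal part comes from $K$. We remove that part by changing the representative $m_v$. ∎

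**Step 5. Uniform bounds away from $Z$.**

**Lemma 5.2.**

1. *$|Q|\in L^2(\hat\mu)$.*
2. *The elements $m_v$ stay in a compact set when $v$ is bounded.*
3. *In local coordinates, $J_y(v)$ and its derivative in $v$ are essentially bounded as long as $f$ and $v$ are bounded and $\Psi_y(v)$ stays in a compact subset of $X\setminus Z$.*

*Proof.* Keep $f$ bounded. The current $\Psi_y^*T_B=T^E_{f\ell^{-1}B}$ then has a potential $\phi$ that is bounded on compact subsets of $E$, uniformly in $y$.

By (3.1), the function $\phi+\varphi_B\circ\Psi_y$ is plurisubharmonic, and its $dd^c$ dominates $\varepsilon_B\Psi_y^*\omega$. Jensen's formula gives
$$\int_{|v|<1}|D\Psi_y|^2\lesssim1+|\varphi_B(\Psi_y(0))|.$$
The right side is integrable. Since $D\Psi_y(v)=Q(q_v(y))\,m_v^{-1}|_E$ and $m_v$ preserves $E$, the restriction of $Q$ to $f^{-1}E$ is in $L^2(\hat\mu)$ for almost every $f$. These subspaces span $V$, which proves (1).

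Next let $x_0=\Psi_y(v_0)\notin Z$. For a uniform $\delta>0$, we may add to $\varphi_B$ a cutoff of $\delta\log|x-x_0|^2$ and keep the left side of (3.1) nonnegative. Call the result $\varphi'$. For a unit vector $v\in E$, the function
$$z\mapsto(\phi+\varphi'\circ\Psi_y)(v_0+zv)-\delta\log|z|^2$$
is subharmonic on the unit disc, and uniformly bounded above near the boundary. Evaluating it at $0$ gives
$$\delta\log|D\Psi_y(v_0)v|^2\le C-\varphi_B(x_0). \tag{5.1}$$
In particular, if $x_0$ is in a given compact subset of $X\setminus Z$, then $\Psi_y$ maps a ball of uniform radius about $v_0$ into one chart and into a slightly larger compact subset of $X\setminus Z$.

Let $(\mathrm B_j)$ be the statement that the derivatives of $\eta_{\hat x}$ up to order $j$ are essentially bounded over compact subsets of $X\setminus Z$. Inequality (5.1) at $v_0=0$, for finitely many $f$, gives $(\mathrm B_1)$.

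Assume $(\mathrm B_j)$, and consider jets of order $j$. For one typical $y$, the formula $m_v=J_y(v)^{-1}q_v(y)$ bounds $m_v$ for $v$ near $0$. Its linear part is unipotent, so $m_v^{-1}$ is bounded too. Scaling by $a$ extends these bounds to all bounded $v$. For a general $y$, the formula $J_y(v)=q_v(y)m_v^{-1}$ now bounds $J_y$ on the uniform ball about $v_0$. The Cauchy estimates bound its derivative at $v_0$.

If $j<5$, take $v_0=0$. We obtain a bound for the derivatives of $\eta_y$ of order $j+1$ with one entry in $E$. Varying $f$ gives $(\mathrm B_{j+1})$. The case $j=5$ gives (2) and (3). ∎

**Lemma 5.3.** *For each $v\in V$ there is a measurable vector field $\xi_v$ on $\mathcal J$, defined $\hat\mu$-almost everywhere, with the following properties. It projects to $Qv$, it is locally bounded over $X\setminus Z$, and*
$$\int d\Theta(\xi_v)\,d\hat\mu=0\quad\text{for every }\Theta\in C_c^1(\mathcal J|_{X\setminus Z}).$$

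*Proof.* The vectors with this property form a real subspace of $V$. Let $V'$ be the largest $G$-submodule contained in it. For a typical $v\in E$, consider the smooth curves
$$q^t(y)=J_y(a_tv)\,a_tm_va_t^{-1}.$$
Since $q^t(a_ty)=a_tq_v(y)$, each $q^t$ preserves the measure. It also preserves the coordinate $f$. So the integral of $\Theta\circ q^t$ over any bounded set of values of $f$ is independent of $t$.

Lemma 5.2 allows us to differentiate at $t=0$. The velocity projects to $Q(q^0(y))\,m_v^{-1}\dot av$, where $\dot a$ is the generator of $\pi(a_t)$. Taking its conditional expectation given $q^0(y)$, we obtain the required field for the vector $f^{-1}m_v^{-1}\dot av$, for almost every $f$. Hence $m_v^{-1}\dot av\in V'$.

Let $v$ tend to an eigenvector $v_0\in E$ of $a$. By Lemmas 5.1 and 5.2(2), $V'$ contains a positive multiple of $v_0$ plus vectors of $E$ with larger eigenvalues. Descending induction on the eigenvalue gives $E\subset V'$. So $V'=V$. ∎

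### 5.2. A homogeneous structure on an open set

**Step 6. The frames are regular on an open set.**

**Proposition 5.4.** *There is a $\Gamma$-invariant open set $U\subset X$ with $\mu'(U)=1$ and the following properties.*

1. *Over $U$, the pairs $(Q,\ell)$ from $\hat X$ agree almost everywhere with a $C^4$ principal $K$-bundle $\hat U$.*
2. *The measure $\mu'$ is a constant multiple of the volume defined by the frames $Q$.*
3. *There is a $\Gamma$-equivariant $C^3$ trivialization $T\hat U\cong\hat U\times\mathfrak h$, whose constant fields form a Lie algebra $\mathfrak h$. The group $G$ acts on $\mathfrak h$ by automorphisms. As a $G$-module, $\mathfrak h=\mathfrak k\oplus V$, where $\mathfrak k=\operatorname{Lie}K$ is vertical. The field $v\in V$ projects to $Qv$ and annihilates $\ell$.*

*Proof.* Over a coordinate ball in $X\setminus Z$, the bundle $\mathcal J$ is a product with fiber $\mathbf J$. For $\Theta\in C_c^\infty(\mathbf J)$, let $\mu_\Theta$ be the projection of $\Theta\hat\mu$ to the ball.

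Let $(v_j)$ be a real basis of $V$, and let $\partial$ be a coordinate vector field. Write $\partial=\sum_jc_j(Q)\,Qv_j$. For a test function $\zeta$ on the ball, apply Lemma 5.3 to $\zeta\,c_j\Theta$ and $\xi_{v_j}$, and sum over $j$:
$$\int\partial\zeta\;d\mu_\Theta=-\int\zeta\sum_jd(c_j\Theta)(\xi_{v_j})\,d\hat\mu.$$
Thus $|\nabla\mu_\Theta|\le C\mu_{\Theta'}$ locally, for any $\Theta'\ge0$ equal to $1$ on $\operatorname{supp}\Theta$. Finitely many applications of the Sobolev embedding show that every $\mu_\Theta$ has a locally Lipschitz density.

Choose a $K$-invariant $\Theta\ge0$ with $\mu_\Theta\ne0$. Then $\mu'$ has an absolutely continuous part, so by ergodicity it is absolutely continuous. On the open set where $\mu_\Theta$ has positive density, the ratios $\mu_{\Theta\Theta''}/\mu_\Theta$ are locally Lipschitz. For $K$-invariant $\Theta''$, these ratios are the values of $\Theta''$ on the section of $\mathcal J/K$ defined by $\hat X$. So this section is locally Lipschitz there.

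Let $U$ be the union of the $\Gamma$-translates of this open set. The density of $\mu'$ with respect to the frame volume is invariant, hence constant. This proves (2).

A $(j+1)$-jet identifies the tangent space of the bundle of $j$-jets, at its truncation, with a fixed $G$-module. This identification is equivariant, and we extend it to the factor $L$ by left translation. By (R1), for $j<5$ the tangent spaces of our Lipschitz bundle of $j$-jets correspond almost everywhere to one fixed submodule. So the derivative of the section of $j$-jets is a smooth function of the section of $(j+1)$-jets. Hence the $1$-jets are $C^4$ and the $2$-jets are $C^3$.

For $j=1$, call the fixed submodule $\mathfrak h$. The structure functions of the resulting trivialization are equivariant. By (R1) they are constant and $G$-invariant. The group $G$ acts trivially on $\mathfrak k$ and on $\operatorname{Lie}L$, and it has no fixed vector in $\mathfrak h/\mathfrak k=V$. This gives the remaining assertions of (3). ∎

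**Step 7. The currents are constant in the frames.**

**Lemma 5.5.** *There is a $G\times K$-equivariant linear map $w\mapsto\sigma_w$ from $W$ to Hermitian forms on $V$ such that $Q^*T_{\ell w}=\sigma_w$ on $\hat U$. For some $K$-invariant $\kappa\in W$, the form $\sigma_\kappa$ is positive definite.*

*Proof.* The expression $t(w\otimes v\otimes\bar v')=T_{\ell w}(Qv,\overline{Qv'})$ defines an equivariant linear map from $W\otimes V\otimes\bar V$ to distributions on $\hat U$. Its image is a quotient $G$-module.

For $w\in W^-$ we have $T_w=\lim(\gamma_0^k)^*\theta_{\gamma^k_{0*}w}$. So $t(w\otimes v\otimes\bar v')$ is a limit of functions bounded by
$$C\,|a^kw|\,|a^kv|\,|a^kv'|\cdot|Q|^2\circ\gamma_0^k.$$
By Lemma 5.2(1), $t$ vanishes on the eigenvectors of $a$ in $W^-\otimes V\otimes\bar V$ with eigenvalue $<1$. By uniform integrability, it sends those with eigenvalue $1$ to $L^1$ functions.

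The subspace $W^-\otimes V\otimes\bar V$ generates the whole module and is stable under $AN^-$. Its image in a nontrivial irreducible quotient therefore contains a nonzero $N^-$-fixed vector, on which $a$ has eigenvalue $<1$. So the image of $t$ has no nontrivial irreducible quotient. It thus consists of $\Gamma$-invariant $L^1$ functions, which are constant. This defines $\sigma$.

The open set $U$ meets $\operatorname{supp}\mu$. So one of the products $S_n$ of Proposition 3.2 is nonzero at some $x\in U$. At $x$, its partial products $S_j=\beta_j\wedge\dots\wedge\beta_1$ are strongly positive forms, and each $\beta_i$ has the form $T_w(x)$.

Let $E'\subset T_xX$ be a nonzero complex subspace. Let $j$ be the first index such that $S_j$ is not pulled back from $T_xX/E'$. For $v\in E'$ and any $(j-1)$-plane $\Pi$,
$$S_j(v\wedge\Pi)=\beta_j(v,\bar v)\,S_{j-1}(\Pi).$$
It follows that $\beta_j|_{E'}$ is semipositive and nonzero. By induction on $\dim E'$, some $T_w(x)$ is positive definite on the kernel of $\beta_j|_{E'}$. Adding a large multiple of $\beta_j$ makes it positive definite on $E'$. Take $E'=T_xX$, and average over $K$ to get $\kappa$. ∎

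**Step 8. Flatness.**

We use the classification of homogeneous Kähler manifolds.

**Theorem 5.6** (Dorfmeister–Nakajima [DN]). *A homogeneous Kähler manifold is a holomorphic fiber bundle over a bounded homogeneous domain. The fiber, with the induced metric, is the product of a flat homogeneous Kähler manifold and a compact simply connected homogeneous Kähler manifold.*

Let $K'\subset\mathrm{GL}(V)$ be the group of isometries of $\sigma_\kappa$ that commute with $\pi(G)$. A *flat chart* is a local biholomorphism $\psi$ from an open subset of $V$ into $U$ such that each $D\psi(z)$ lies in $QK'$, for a frame $Q$ at $\psi(z)$. Flat charts are local isometries for the metric defined by $\sigma_\kappa$. So two of them differ locally by an affine map with linear part in $K'$. If $\psi$ is a flat chart, so is $\gamma\circ\psi\circ\pi(\gamma)^{-1}$.

**Proposition 5.7.** *Every point of $U$ lies in the image of a flat chart.*

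*Proof.* By Proposition 5.4(3), the class $\ell\kappa$ is locally constant on $\hat U$. So $\sigma_\kappa$ defines a Kähler metric on $U$, and a $2$-cocycle on $\mathfrak h$ with kernel $\mathfrak k$.

Let $H$ be the simply connected group with Lie algebra $\mathfrak h$, and let $K_0$ be the connected subgroup with Lie algebra $\mathfrak k$. It is closed, being the identity component of a stabilizer for the affine coadjoint action defined by the cocycle. Hence $U$ is locally isomorphic to the simply connected homogeneous Kähler manifold $\mathcal M=H/K_0$.

The group $G$ acts holomorphically on $\mathcal M$ and normalizes $H$. It fixes the base point, with tangent representation $\pi$. It preserves the volume form, and therefore the Ricci form.

The fibers in Theorem 5.6 are the common level sets of the bounded holomorphic functions. So $G$ acts on the base domain, fixing a point and preserving the Bergman metric. No nonzero quotient of $V$ carries a $G$-invariant inner product, so the base is a point. The Ricci form is then semipositive, and it is positive on the compact factor. Since it is $G$-invariant, that factor is also a point. Thus $\mathcal M\cong(V,\sigma_\kappa)$.

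Each element of $G$ sends the flat metric to another $H$-invariant metric. It is therefore Lipschitz, hence linear by Liouville's theorem. The linear parts of the elements of $H$ form a bounded set that is invariant under conjugation by $\pi(G)$. So they commute with $\pi(G)$, and lie in $K'$. The local isomorphisms from $\mathcal M$ to $U$ are therefore flat charts. ∎

## 6. Proof of Theorem 1.2

We need one more published result.

**Theorem 6.1** (Ivashkovich [I]). *A meromorphic map from a Hartogs figure to a compact Kähler manifold extends meromorphically to the surrounding polydisc.*

*Proof of Theorem 1.2.* Assume that (a) fails. By Lemma 2.2, Sections 3–5 apply.

*Extending a flat chart.* Choose a basis $v_1,\dots,v_n$ of $V$ such that each $v_j$ lies in the unstable space of $\pi(\gamma)$ for some $\Gamma$-conjugate $\gamma$ of $\gamma_0$. For almost every $x\in U$, the points $\gamma^{-k}x$ return infinitely often to a compact subset of $U$. At those times there are flat charts $\psi_k$ of uniform radius centered at $\gamma^{-k}x$. The flat charts $\gamma^k\circ\psi_k\circ\pi(\gamma)^{-k}$ are centered at $x$, and their domains contain arbitrarily large discs in $\mathbb Cv_j$. Consequently, a flat chart extends as a flat chart along the whole line $z+\mathbb Cv_j$, for almost every $z$ in its domain.

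Let $\mathcal D\to V$ be the maximal Riemann domain to which one flat chart extends meromorphically. By Theorem 6.1, $\mathcal D$ is pseudoconvex. If $\delta_j$ is its boundary distance in the direction $v_j$, then $-\log\delta_j$ is plurisubharmonic or identically $-\infty$. It equals $-\infty$ on a set of positive measure, so $\delta_j\equiv\infty$. Thus $n$ independent translation fields are complete on $\mathcal D$, and $\mathcal D=V$.

We obtain a meromorphic map $\Psi:V\dashrightarrow X$. The open set $V^\circ$ on which $\Psi$ is a flat chart has full measure, by Fubini's theorem in the directions $v_1,\dots,v_n$.

*The torus.* Let $\mathcal A$ be the group of affine maps $g$ with linear part in $K'$ and $\Psi\circ g=\Psi$. It is discrete, because $\Psi$ is locally injective on $V^\circ$. By analytic continuation, two points of $V^\circ$ with the same image lie in one $\mathcal A$-orbit. So $V^\circ/\mathcal A$ embeds in $U$, preserving volume. By Proposition 5.4(2), $\mathcal A$ has finite covolume.

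By Bieberbach's theorem, the translations in $\mathcal A$ form a lattice $\Lambda$ of finite index. Put $\mathbb T=V/\Lambda$ and $F=\mathcal A/\Lambda$. Then $\Psi$ induces a dominant meromorphic map $\mathbb T/F\dashrightarrow X$ that is injective on a set of full measure. This map is bimeromorphic.

For $\gamma\in\Gamma$, the maps $\gamma\circ\Psi\circ\pi(\gamma)^{-1}$ and $\Psi$ are flat charts almost everywhere, with overlapping images. So $\gamma\circ\Psi=\Psi\circ g$ for an affine map $g$ with linear part in $\pi(\gamma)K'$. This map normalizes $\mathcal A$, so it acts on $\mathbb T$.

*The morphism.* Let $\tilde X$ be an equivariant Kähler resolution of the graph, with projections $p_1$ to $X$ and $p_2$ to $\mathbb T/F$. The space $H^{1,1}(\tilde X,\mathbb R)$ is spanned by $p_2^*H^{1,1}(\mathbb T,\mathbb R)^F$ and by the finitely many $p_2$-exceptional divisors, which $\Gamma$ permutes. Hence $p_1^*B=p_2^*B'$ for some class $B'$. This class is big, so it is Kähler on $\mathbb T$. Since $p_2^*B'$ vanishes on the fibers of $p_1$, the map $p_2$ contracts these fibers. It therefore factors through a morphism $X\to\mathbb T/F$, and (b) holds.

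*The cases are exclusive.* Assume (b). For each $\Gamma$-conjugate $\gamma$ of $\gamma_0$, there is a $K'$-invariant semipositive Hermitian form on $V$ whose kernel is the sum of the stable and neutral spaces of $\pi(\gamma)$. It defines a class on $X$ that $\gamma_*$ contracts to zero. An invariant movable class annihilates all these classes. A finite sum of them is positive definite on $V$, hence big on $X$. So the movable class is zero. ∎

*Proof of Corollary 1.3.* Let $d_q$ be the dominant degree of $\gamma$. Put $\beta_k=(\gamma^k)^*\omega+(\gamma^{-k})^*\omega$. Expanding the products gives
$$\beta_k^n\gtrsim d_q^{2k},\qquad\beta_k^{n-1}\cdot\omega\le k^{O(1)}\max_i\,(d_id_{i+1})^k.$$
Since $d_id_{i+1}<d_q^2$, we have $\beta_k^n>3n\,\beta_k^{n-1}\cdot\omega$ for large $k$.

Popovici [P] proved that if $\beta,\beta'$ are nef and $\beta^n>n\,\beta^{n-1}\cdot\beta'$, then $\beta-\beta'$ is big. So $\beta_k-3\omega$ is big. A nonzero invariant movable class $\alpha$ would satisfy $\alpha\cdot(\beta_k-3\omega)=-\alpha\cdot\omega<0$, which is impossible. Hence (a) fails. ∎

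*Proof of Corollary 1.4.* By duality and semisimplicity, (a) fails. The exceptional locus of $X\to\mathbb T/F$ is a divisor, because the target has quotient singularities. Its class is invariant, so the locus is empty and $X=\mathbb T/F$.

Since this quotient is smooth, the stabilizers in $F$ are generated by complex reflections. A reflection commuting with $\pi(G)$ would give a one-dimensional subrepresentation, which would be trivial. So $F$ acts freely. ∎

## Appendix A. Proof of Proposition 3.1

The currents with continuous potentials and class in $W$ form an extension of $W$ by $C^0(X)/\mathbb R$. The group $\Gamma$ acts isometrically on this kernel, for the oscillation norm. We must split the extension equivariantly.

Complexify, and decompose $W$ into tensor products of an irreducible $G$-module and a unitary $L$-module. The unitary factor can be absorbed into the coefficients. We are reduced to an extension of Banach $\Gamma$-modules
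$$0\to\mathcal B\to\mathcal E\to W\to0.$$
Here $W$ is a nontrivial irreducible complex $G$-module, and $\mathcal B$ is isometric. A linear section $\theta$ satisfies $\|\gamma\theta_w-\theta_{\gamma w}\|\le e^{C|\gamma|}|w|$. Let $w_0\in W$ be a lowest weight vector.

**Lifts along the walls.** For each simple restricted root $\alpha$, choose $b_\alpha\in A$ on which $\alpha$ vanishes and all other simple roots are positive. Since the rank is at least two, $b_\alpha\ne1$. The eigenspace $W^\alpha$ of its smallest eigenvalue is therefore exponentially contracted by $b_\alpha$. It contains $w_0$, and it is stable under the parabolic group
$$P_\alpha=\{g:\ b_\alpha^kgb_\alpha^{-k}\text{ is bounded for }k\ge0\}.$$

Write $b_\alpha^kg=f_k\gamma_k$. For $w\in W^\alpha$ and almost every $g$, set
$$\mathcal L_\alpha(g,w)=\lim_k\gamma_k^{-1}\theta_{\gamma_kg^{-1}w}.$$
We have $\gamma_kg^{-1}w=f_k^{-1}b_\alpha^kw$. By (R3), consecutive terms differ by exponentially small elements of $\mathcal B$. So the limit exists and lifts $g^{-1}w$, and $\gamma_k\mathcal L_\alpha(g,w)\to0$ exponentially.

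Because $\mathcal B$ is isometric, no other lift tends to zero under $\gamma_k$, even along a subsequence. This uniqueness and (R3) give, almost everywhere,
$$\mathcal L_\alpha(g\gamma^{-1},w)=\gamma\mathcal L_\alpha(g,w),\qquad\mathcal L_\alpha(g'g,g'w)=\mathcal L_\alpha(g,w)\quad(g'\in P_\alpha). \tag{A.1}$$

Let $\alpha'$ be another simple root, and write $b_{\alpha'}^kg=f_k'\gamma_k'$. Since $b_{\alpha'}\in P_\alpha$,
$$\gamma_k'\mathcal L_\alpha(g,w_0)=\mathcal L_\alpha(f_k',b_{\alpha'}^kw_0).$$
By recurrence, this tends to zero along a subsequence. Hence $\mathcal L(g):=\mathcal L_\alpha(g,w_0)$ does not depend on $\alpha$.

**Local boundedness.** By (A.1), for almost every $g$ the function $g'\mapsto\mathcal L(g'g)$ on $P_\alpha$ is a linear function of $g'^{-1}w_0$. Such functions are real-analytic, and their scalar components lie in a fixed finite-dimensional space. So there is $C$ with the following property. If $\|\mathcal L(g)\|>CR$, then $\|\mathcal L(g'g)\|>R$ for at least half of the $g'$ in a fixed compact neighborhood of $1$ in $P_\alpha$.

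The groups $P_\alpha$ generate $G$. Thus a suitable product $g_m\cdots g_1$ of random elements of these neighborhoods has an absolutely continuous law. If $\|\mathcal L(g)\|>C^mR$, then $\|\mathcal L(g_m\cdots g_1g)\|>R$ with probability at least $2^{-m}$. For $g$ in a given compact set, this is impossible once $R$ is large. So $\mathcal L$ is locally essentially bounded, and it defines an $\mathcal E$-valued distribution on $G$.

**Linearity.** For each $\alpha$, the map $w\mapsto\mathcal L_\alpha(\cdot,w)$ is $P_\alpha$-equivariant from $W^\alpha$ to distributions, where $G$ acts by left translation. It sends $w_0$ to $\mathcal L$. The $\mathfrak{sl}_2$ of each simple root of $\mathfrak g_{\mathbb C}$ lies in the complexified Lie algebra of some $P_\alpha$. So $\mathcal L$ is a lowest weight vector, killed by the same powers of the simple root vectors as $w_0$.

These relations are the standard presentation of $W$. Hence $w_0\mapsto\mathcal L$ extends to a $\mathfrak g$-equivariant map $w\mapsto\mathcal L_w$ on $W$. Then $T_w:=\mathcal L_{gw}(g)$ is independent of $g$, and $\mathcal L(g)=T_{g^{-1}w_0}$. The vectors $g^{-1}w_0$ span $W$. So $T$ is a section, and it is $\Gamma$-equivariant by (A.1). ∎

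## Appendix B. Proof of Lemma 4.1

Choose a norm on $V$ for which the eigenspaces of $a$ are orthogonal. Choose $b$ with $e^b>2\|\pi(a)^{\pm1}\|$, and $M$ with $sM>12(b+s)$. This can be done for all $n$-dimensional $\pi$ at once.

Put $y_k=a^{-k}y$. The jets $\eta_y$ conjugate two log-integrable cocycles. Hence, for almost every $y$, the jets $\eta_{y_k}$ and their inverses grow subexponentially. By (R3), so do the derivatives of the fiber maps up to order $M+1$.

Fix $R>0$, and set $\vartheta_m=\eta_{y_{m-1}}^{-1}\circ a\circ\eta_{y_m}$. By (4.1), there is $m_0$ such that for $m\ge m_0$, on the ball of radius $3Re^{-ms}$, the map $\vartheta_m$ is defined, is $e^b$-Lipschitz, and differs from $\pi(a)$ by at most $e^{-msM}$. Define
$$G_k=a^k\circ\eta_{y_k}\circ\pi(a)^{-k},\qquad\mathcal N_k=\{z:\ |a^{-m}z|\le Re^{-ms}\text{ for }0\le m\le k\}.$$

Let $z\in\mathcal N_k$ and $m_0\le m<k$, with $m_0$ large. By descending induction, $\vartheta_{m+1}\circ\dots\circ\vartheta_k(a^{-k}z)$ lies within
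$$\sum_{j>m}e^{b(j-m)}e^{-jsM}\le Re^{-ms}$$
of $a^{-m}z$. So these trajectories stay in the balls where our estimates hold. Compare the trajectories that start at times $k$ and $k+1$. In the chart $a^{m_0}\circ\eta_{y_{m_0}}$, we get
$$|G_{k+1}-G_k|\le e^{-ksM/2}\quad\text{on }\mathcal N_{k+1}. \tag{B.1}$$

For $R\ge2$, the set $\mathcal N_k$ contains the $e^{-k(b+s)}$-neighborhood of $E\cap B_{R/2}$. By (B.1) and the Cauchy estimates, the $5$-jets of $G_k$ at points $v\in E$ converge locally uniformly. Call the limit $J_y(v)$. Each $G_k$ has the same $M$-jet at $0$ as $\eta_y$. This gives (1), apart from invertibility.

For (2), let $g\in AN$. The elements $g_k=a^{-k}ga^k$ are bounded, and $a^{-k}gy=g_ky_k$. By (R3), the fiber map of $g_k$ at $y_k$ has word length $o(k)$. So $\eta_{g_ky_k}^{-1}\circ g_k\circ\eta_{y_k}$ differs from $\pi(g_k)$ by at most $e^{-ksM}$ on balls of radius $O(e^{-ks})$. The argument for (B.1) then shows that $g\circ G_k$ and the map $G_k\circ\pi(g)$ built from $gy$ have the same limiting jets along $E$.

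The jet $J_y(v)$ is invertible for $v$ near $0$. Applying (2) to $a^{-k}$, along returns to a Lusin set, shows that it is invertible for all $v$.

Finally, $\|\pi(a)^{k-m}\Delta_k\|\le e^{-ms}$ for $0\le m\le k$. So for $z\in B_R$, the point $z_k=a^k\Delta_kz$ lies in $\mathcal N_k$ and tends to $\mathrm{pr}\,z$. By (B.1), $\Phi_{y,k}(z)=G_k(z_k)$ is within $O(e^{-msM/2})$ of $G_m(z_k)$. Let $k\to\infty$, and then $m\to\infty$. This proves (3). ∎
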